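# The Gauss–Bonnet–Chern theorem on Baily–Borel compactifications of period images

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Kollár and of Lu and Douglas, the Chern–Weil forms of Hodge bundles compute Chern classes on smooth normal crossing compactifications. We extend this to singular compactifications, to which the bundles need not extend. All the Chern–Weil forms define cohomology classes on a compactification as soon as one of them does, namely the Kähler form of the Hodge metric. The classes are canonical, functorial, of the expected Hodge level, and satisfy the relations of the compact dual. The result applies to the Baily–Borel compactification of every period image. It thereby extends the theorems of Goresky–Pardon and Looijenga from locally symmetric varieties to arbitrary variations of Hodge structure.

## 1. Introduction

### 1.1. Previous results

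Lu and Douglas [LD, Theorem 4.1] proved that polynomials in the Chern forms of the Hodge bundles $F^p/F^q$ have rational integrals over subvarieties of a moduli space, and compute the corresponding Chern classes on a compactification. Their compactification is smooth, with normal crossing boundary and unipotent monodromy, so the bundles extend to it. In that setting Cattani–Kaplan–Schmid [CKS] had treated the first Chern form, Kollár [Ko, Theorem 5.20] all Chern forms of the graded Hodge bundles, and Mumford [Mu] automorphic bundles.

The natural compactifications are singular. The best results on them that I know are the following.

* **Locally symmetric varieties.** Goresky and Pardon [GP] lifted the Chern classes of automorphic bundles to the complex cohomology of the Baily–Borel compactification. Looijenga [Lo] proved that the lift of $c_k$ lies in $F^kH^{2k}$ and that it need not be rational. See also [Na], and [EH] for an $\ell$-adic version.
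* **General variations.** Bakker, Filipazzi, Mauri and Tsimerman [BFMT] constructed a Baily–Borel compactification of every period image. A power of one particular line bundle, the Griffiths bundle, descends to it; see also [GGR]. Other determinants of Hodge bundles need not descend, by an example of Bakker in [GGR]. I know of no result for higher Chern classes in this generality.

### 1.2. Setting

Varieties are complex and reduced, possibly singular and reducible. Let $M$ be a connected quasi-projective variety and $V$ a polarized real variation of Hodge structure of weight $w$ on $M$. If $M$ is singular, transversality is required after pullback to complex manifolds.

A *log pair over $M$* is a smooth projective $X$, a simple normal crossing divisor $D$, and a morphism $X\setminus D\to M$. We assume that $V$ has unipotent local monodromy on every log pair over $M$. For integral variations this holds on a finite étale cover, and Theorem B does not assume it.

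Put $E^p=F^p/F^{p+1}$ and $E=\bigoplus E^p$. Let $\nabla^h$ be the Chern connection of the Hodge metric $h$ on $E$. The *Griffiths bundle* is $\Lambda=\bigotimes(\det E^p)^{\otimes p}$. Its Chern form $\omega_H$ is the Kähler form of the generalized Hodge metric [LD, §5]. A bar denotes the canonical extension over a log pair.

Fix $o\in M$ and a finite set $\mathbf t$ of flat real tensors of $V$ of type $(0,0)$, whose stabilizer $G\subset GL(V_{o,\mathbb C})$ is connected and reductive. Let $L\subset G$ be the stabilizer of the Hodge decomposition, and let $\check{\mathbb D}=G/\mathrm{Stab}(F_o)$ be the compact dual. Then $E$ has structure group $L$. For Hodge bundles it suffices to take $\mathbf t=\emptyset$, so that $L=\prod GL(E^p_o)$. Other choices cover automorphic bundles.

The space $H^{2k}(BL,\mathbb Q)$ is spanned by the Chern characters $\mathrm{ch}_k(\tau)$ of the representations $\tau$ of $L$. An element $P$ has a Chern–Weil form $P(\nabla^h)$. By Borel's theorem, $H^*(\check{\mathbb D},\mathbb Q)$ is the quotient of $H^*(BL,\mathbb Q)$ by the ideal generated by the $\mathrm{ch}_k(\tau)$ with $k>0$ and $\tau$ a representation of $G$.

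Let $j:M\hookrightarrow Y$ be a projective compactification. We call $Y$ *normal at infinity* if $\mathcal O_Y$ is integrally closed in $j_*\mathcal O_M$. Every normal $Y$ has this property. A *model* of $Y$ is a surjective morphism $f:X\to Y$ such that $X$ is smooth and projective, possibly disconnected, and $D=f^{-1}(Y\setminus M)$ is a simple normal crossing divisor.

### 1.3. New results

**Theorem A.** *Let $Y$ be normal at infinity. The following are equivalent.*

**(a)** *There is $c\in H^2(Y,\mathbb C)$ with $\int_C\omega_H=\langle c,[\overline C]\rangle$ for every irreducible algebraic curve $C\subset M$.*

**(b)** *On one, equivalently every, model $f:X\to Y$, the bundle $\overline\Lambda$ has degree zero on all curves contracted by $f$.*

**(c)** *There is a homomorphism of graded rings $\chi:H^*(BL,\mathbb Q)\to H^*(Y,\mathbb C)$ such that*
$$\int_Z P(\nabla^h)=\langle\chi(P),[\overline Z]\rangle$$
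*for every irreducible $k$-dimensional subvariety $Z\subset M$ and every $P\in H^{2k}(BL,\mathbb Q)$.*

*When they hold, there is a canonical choice $\chi_Y$ of $\chi$, with the following properties.*

1. ***Chern–Weil formula.*** *We have $\chi_Y(P)|_M=P(E)$. Let $(X,D)$ be a log pair over $M$ whose structure map extends to $g:X\to Y$. Then $P(\nabla^h)$ is integrable and defines a closed current on $X$, with class $P(\overline E)=g^*\chi_Y(P)$. The same holds for polynomials in the Chern forms of the bundles $F^p/F^q$. In particular the integrals in (c) are rational.*
2. ***Hodge level.*** *The class $\chi_Y(P)$ lies in $F^kH^{2k}(Y,\mathbb C)$ and is rational modulo $W_{2k-1}$.*
3. ***Functoriality.*** *Let $Y'\supset M'$ be normal at infinity, and let $\varphi:Y'\to Y$ be a morphism with $\varphi(M')\subset M$. Then $(Y',\varphi^*V)$ satisfies (b), and $\chi_{Y'}=\varphi^*\chi_Y$.*
4. ***Relations.*** *The map $\chi_Y$ factors through $H^*(\check{\mathbb D},\mathbb Q)$.*

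*If moreover $V$ is integral, then on any model the classes $c_k(\overline E^p)\in CH^k(X)_{\mathbb Q}$ are pullbacks of unique classes in the operational Chow group $A^k(Y)_{\mathbb Q}$.*

The theorem of Lu and Douglas is, after their passage to a finite cover, property 1 for smooth $Y$ with normal crossing boundary. In that case (b) is vacuous.

**Theorem B.** *Let $M\subset\Gamma\backslash\mathbb D$ be a period image, with $\Gamma$ arithmetic, and let $M^{BB}$ be its Baily–Borel compactification [BFMT].*

*(i) If $\Gamma$ is neat, all conclusions of Theorem A hold for $Y=M^{BB}$.*

*(ii) For arbitrary $\Gamma$ there are canonical classes*
$$c_k^{BB}(E^p)\in F^kH^{2k}(M^{BB},\mathbb C),\qquad \prod_p c^{BB}(E^p)=1,$$
*with the following property. Let $S$ be an irreducible $k$-dimensional variety carrying a variation with period map $\phi:S\to M$. For every rational polynomial $P$ of weighted degree $k$ in the Chern classes of the Hodge bundles,*
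$$\int_S P(\nabla^h)=\big\langle P(c^{BB}),\phi_*[S]\big\rangle\in\mathbb Q .$$
*Here $\phi_*[S]=\deg(\phi)\,[\overline{\phi(S)}]$, which is zero if $\phi$ is not generically finite.*

Thus the Chern numbers of Lu and Douglas depend only on a homology class in $M^{BB}$. This includes their Weil–Petersson Chern numbers [LD, Theorem 6.3], because the tangent bundle of a moduli space of Calabi–Yau $n$-folds is isometric to $\mathrm{Hom}(E^n,E^{n-1})$.

In view of [Lo], one should not expect $\chi_Y(P)$ itself to be rational. I do not compare it with the particular lift constructed in [GP].

### 1.4. Method and credit

A flat filtration opposite to $F$ puts a flat connection on $\overline E$. Such filtrations come from limit mixed Hodge structures [D2, FP]. Green, Griffiths and Robles [GGR] showed that the relevant filtration, the reduced limit period filtration, is constant along the fibres of their completed period map. We prove the version we need in §5. The idea of gluing local flat connections whose differences are nilpotent along fibres comes from [GP] and [Lo].

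Those two papers use retractions onto boundary strata, which come from the group theory of the locally symmetric case. We replace them by the commutator formula (3.2) and a descent criterion for holomorphic forms (§6). The formula also gives a short proof of the known smooth case (§4).

## 2. Facts about degenerations

Let $(X,D)$ be a log pair and $U=X\setminus D$. The Deligne extension $(\overline V,\nabla)$ has nilpotent residues, and $F$ extends to a filtration by subbundles. Both commute with pullback by morphisms of log pairs. The connection induces the Higgs field
$$\theta:\overline E^p\to\overline E^{p-1}\otimes\Omega^1_X(\log D),\qquad \theta\wedge\theta=0.$$

On $U$, the Hodge decomposition gives a $C^\infty$ isometry $\sigma_h:E\to V$, and $\sigma_h^{-1}\nabla\sigma_h=\theta+\nabla^h+\theta^*$. Flatness gives
$$\nabla^h\theta=0,\qquad \Theta^h=-[\theta,\theta^*],\qquad \omega_H=\tfrac{i}{2\pi}\operatorname{tr}(\theta\wedge\theta^*)\ge0, \tag{2.1}$$
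where $\Theta^h$ is the curvature of $\nabla^h$.

A *chart at $x\in X$* is a polydisc with coordinates $s_1,\dots,s_n$ centred at $x$, in which $D=\{s_1\cdots s_r=0\}$. Let $H$ be the space of multivalued flat sections, with its real structure and its monodromy logarithms $N_1,\dots,N_r$. Put $z_j=(2\pi i)^{-1}\log s_j$. The sections $\tilde v=\exp(\sum z_jN_j)v$, for $v\in H$, trivialize $\overline V$. In this trivialization $\nabla=d+\sum N_j\,dz_j$, and the Hodge filtration is a holomorphic family $F(s)$ of filtrations of $H$.

For $I\subset\{1,\dots,r\}$, let $D_I=\{s_j=0,\ j\in I\}$, and let $D_I^\circ$ be its open stratum. We use the same notation for global strata. Let $W^I$ be the monodromy filtration of $N_I=\sum_{j\in I}N_j$, centred at $w$. On $D_I^\circ$ put
$$\widehat F_I(s)=\exp\Big(\sum_{j\le r,\ j\notin I}z_jN_j\Big)F(s).$$

We use the following results of [Sc, CK, CKS, Ka].

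**(H1)** Every strictly positive combination of the $N_j$, $j\in I$, has monodromy filtration $W^I$. For $s\in D_I^\circ$, the pair $(W^I,\widehat F_I(s))$ is a real mixed Hodge structure, the *limit at $s$*. The $N_j$ with $j\in I$ are morphisms of type $(-1,-1)$. The family $\widehat F_I$ satisfies Griffiths transversality. It induces polarizable variations on the $\mathrm{Gr}_l^{W^I}$, which are independent of the chart.

**(H2)** Let $I\subset J$, and let $N'$ be a strictly positive combination of the $N_j$, $j\in J\setminus I$. Then $W^J$ induces on $\mathrm{Gr}^{W^I}_l$ the monodromy filtration of $N'$, centred at $l$.

**(H3)** Suppose $w=0$, and put $\lambda_j=-\log|s_j|$. If $v\in\bigcap_iW^{\{1,\dots,i\}}_{l_i}$, then near $x$, on the region $\lambda_1\ge\dots\ge\lambda_r$,
$$|\tilde v|_h^2\le C(\lambda_1/\lambda_2)^{l_1}\cdots(\lambda_{r-1}/\lambda_r)^{l_{r-1}}\lambda_r^{\,l_r}.$$

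**(H4)** The Higgs field is *Poincaré bounded*: its norm with respect to $h$ and the Poincaré metric of the punctured polydisc is bounded near $x$.

## 3. Opposite filtrations

Let $O\subset X$ be open. Let $\Psi$ be an increasing filtration of $V_{\mathbb C}|_{O\setminus D}$ by local subsystems. In a chart it is an $N_j$-stable filtration of $H$, so it extends to a filtration of $\overline V|_O$ by subbundles. We call $\Psi$ *opposite* if:

* **(O1)** $\overline V=F^{p+1}\oplus\Psi_p$ at every point of $O$, for all $p$;
* **(O2)** $N_j\Psi_p\subset\Psi_{p-1}$ in every chart contained in $O$;
* **(O3)** every $t\in\mathbf t$ lies in $\Psi_0$, for the induced filtration on tensors.

These conditions are preserved by pullback along morphisms of log pairs.

### 3.1. Local existence

For an increasing filtration $W$ and a decreasing filtration $F$, put
$$\Phi_p(W,F)=\sum_lF^{l-p}\cap W_l .$$
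If $g$ preserves $W$, then $\Phi(W,gF)=g\Phi(W,F)$. For a real mixed Hodge structure with Deligne bigrading $I^{a,b}$,
$$\Phi_p=\bigoplus_{b\le p}I^{a,b},\qquad \overline{\Phi_p}=\bigoplus_{a\le p}I^{a,b}.$$
The second formula holds because $\overline{I^{a,b}}\equiv I^{b,a}$ modulo $\bigoplus_{c<b,\,d<a}I^{c,d}$.

Let $\Phi^x$ be this filtration for the limit at $x$, and let $\Psi^x$ be its complex conjugate. By (H1), every $N_j$ lowers both filtrations by one. So $\Psi^x$ defines a filtration by local subsystems on the chart, satisfying (O2). Condition (O1) holds at $x$, hence near $x$. A tensor $t\in\mathbf t$ is killed by the $N_j$, so it lies in $F^0\cap W_0\subset\Phi_0^x$. Since $t$ is real, (O3) follows. Thus $\Psi^x$ is opposite near $x$.

**Lemma 3.1.** *If $g:(X',D')\to(X,D)$ is a morphism of log pairs and $g(x')=x$, then $g^*\Psi^x=\Psi^{x'}$ near $x'$. In particular the germ $\Psi^x$ does not depend on the chart.*

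*Proof.* Write $s_j\circ g=e^{2\pi ic_j}\prod_k(s'_k)^{m_{jk}}$ for $j\le r$. For each $j$, some $m_{jk}$ is positive. The new monodromy logarithms are $N'_k=\sum_jm_{jk}N_j$, so the two limits have the same weight filtration by (H1). Their Hodge filtrations differ by $\exp(\sum c_j(0)N_j)$, which preserves $\Phi^x$. ∎

### 3.2. The flat connections

An opposite filtration gives a holomorphic isomorphism $\sigma:\overline E\to\overline V$, which lifts $\overline E^p$ to $F^p\cap\Psi_p$. The connection maps $F^p\cap\Psi_p$ into $(F^{p-1}\cap\Psi_p)\otimes\Omega^1(\log D)$. Therefore
$$\sigma^{-1}\nabla\sigma=\nabla^\Psi+\theta, \tag{3.1}$$
where $\nabla^\Psi$ preserves the grading. It is the connection induced on $\mathrm{Gr}^\Psi\overline V$, so it is flat. By (O2) it has no poles.

Each $t\in\mathbf t$ has a class $\mathrm{gr}\,t$, a tensor of degree zero on $\overline E$. By (O3), $\sigma(\mathrm{gr}\,t)=t$. Separating degrees in $\nabla t=0$ shows that both $\nabla^\Psi$ and $\theta$ kill $\mathrm{gr}\,t$. The same argument applies to $\nabla^h$.

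The grading and the tensors $\mathrm{gr}\,t$ are thus parallel for holomorphic connections near every point of $X$. So they reduce the structure group of $\overline E$ to $L$, and $\nabla^\Psi$ and $\nabla^h$ are $L$-connections. Let $\mathfrak g\subset\mathrm{End}\,\overline E$ be the annihilator of the $\mathrm{gr}\,t$. It is the bundle associated with $\mathrm{Lie}\,G$, and $\theta$ takes values in it.

Along $D_I$, let $W^I_l\overline E^p$ be the image of $F^p\cap W_l^I$.

**Lemma 3.2.** *(i) Along $D_I$, the map $\sigma$ carries $W^I\overline E$ onto $W^I$.*

*(ii) Let $\Psi,\Psi'$ be opposite filtrations with splittings $\sigma,\sigma'$. Write $u=\sigma^{-1}\sigma'=1+u_1+u_2+\cdots$, where $u_k$ raises degree by $k$. Then*
$$\nabla^{\Psi'}-\nabla^\Psi=[\theta,u_1]. \tag{3.2}$$
*The section $u_1$ lies in $\mathfrak g$, and it preserves $W^I\overline E$ along $D_I$.*

*(iii) On $O\setminus D$, formula (3.2) also holds with $\nabla^h$ and $\sigma_h$ in place of $\nabla^{\Psi'}$ and $\sigma'$.*

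*Proof.* Taking residues in (3.1) shows that $\sigma^{-1}N_I\sigma$ is homogeneous of degree $-1$ along $D_I$. Its monodromy filtration $\sigma^{-1}W^I$ therefore consists of graded subspaces. So it equals the induced filtration, which proves (i).

The degree zero part of the identity $(\nabla^\Psi+\theta)u=u(\nabla^{\Psi'}+\theta)$ is
$$\nabla^\Psi+\theta u_1=\nabla^{\Psi'}+u_1\theta .$$
This is (3.2). In (iii) the extra term $\theta^*$ has degree $+1$ and does not contribute. Since $u$ fixes $\mathrm{gr}\,t$, its degree one part kills $\mathrm{gr}\,t$. By (i), $u$ preserves the graded filtration $W^I\overline E$, and hence so does $u_1$. ∎

### 3.3. Gluing

Let $\Psi^i$ be opposite filtrations on the members of a finite open cover of $X$, and let $\rho_i$ be a subordinate partition of unity. Then
$$\nabla^\rho=\sum_i\rho_i\nabla^{\Psi^i}$$
is a smooth $L$-connection on $\overline E$ over all of $X$. Locally choose one of the filtrations, call it $\Psi^0$, and put $\beta_i=\nabla^{\Psi^i}-\nabla^{\Psi^0}$. These are holomorphic 1-forms, and flatness gives $\nabla^{\Psi^0}\beta_i=-\beta_i\wedge\beta_i$. So the curvature of $\nabla^\rho$ is
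$$\Theta^\rho=\sum_id\rho_i\wedge\beta_i-\sum_i\rho_i\,\beta_i\wedge\beta_i+\sum_{i,k}\rho_i\rho_k\,\beta_i\wedge\beta_k. \tag{3.3}$$

## 4. The smooth case

**Proposition 4.1.** *On a log pair, $P(\nabla^h)$ is integrable and defines a closed current of class $P(\overline E)$. The same holds for polynomials in the Chern forms of the bundles $F^p/F^q$.*

*Proof.* We first show that $u_1$ in Lemma 3.2(iii) has bounded Hodge norm near each point of $O$.

Let $\kappa$ act on $\overline E^p$ as multiplication by $p$, and let $\xi=\sigma\kappa\sigma^{-1}$, a holomorphic section of $\mathrm{End}\,\overline V$. The degree one part of $\sigma_h^{-1}\xi\sigma_h=u^{-1}\kappa u$ is $[\kappa,u_1]=u_1$. Hence $|u_1|_h\le|\xi|_h$. By Lemma 3.2(i), $\xi$ takes values in $W_0^I(\mathrm{End}\,H)$ along $D_I$.

By symmetry we may work on the region $\lambda_1\ge\dots\ge\lambda_r$ of a chart. Put $\xi_j(s)=\xi(0,\dots,0,s_{j+1},\dots,s_n)$, so that
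$$\xi=\xi_r+\sum_{j=1}^r(\xi_{j-1}-\xi_j).$$
Apply (H3) to $\mathrm{End}\,V$. The values of $\xi_r$ lie in every $W_0^{\{1,\dots,i\}}$, so $\xi_r$ is bounded. The difference $\xi_{j-1}-\xi_j$ has coefficients $O(|s_j|)$, and its values lie in $W_0^{\{1,\dots,i\}}$ for $i<j$. Take $l_i=0$ for $i<j$ and $l_i=m\gg0$ for $i\ge j$. The squared norm of the difference is then $O(|s_j|^2\lambda_j^m)$, which is bounded.

By (H4), each $\nabla^h-\nabla^{\Psi^i}$ is therefore Poincaré bounded. So are $A=\nabla^h-\nabla^\rho$, the forms $\beta_i$, and, by (3.3) and (2.1), the curvatures $\Theta^\rho$ and $\Theta^h$. For $0\le\mu\le1$, the curvature of $\nabla^\rho+\mu A$ is
$$\Theta_\mu=(1-\mu)\Theta^\rho+\mu\Theta^h-\mu(1-\mu)A\wedge A.$$
The polarization $\widetilde P$ of $P$ is $\nabla^h$-parallel, so it has bounded norm. Hence the transgression form
$$\eta=k\int_0^1\widetilde P(A,\Theta_\mu,\dots,\Theta_\mu)\,d\mu \tag{4.1}$$
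and its differential $d\eta=P(\nabla^h)-P(\nabla^\rho)$ are Poincaré bounded. Such forms are integrable, and $d[\eta]=[d\eta]$ as currents on $X$ [Mu, §1]. This proves the first assertion.

Use $\sigma_h$ to identify $F^p/F^q$ with $\bigoplus_{p\le a<q}E^a$. Let $\theta_0$ be the part of $\theta$ between these summands. The Chern connection of $F^p/F^q$ is $\nabla^h+\theta_0^*-\theta_0$, and by (2.1) its curvature is $\Theta^h+(\theta_0^*-\theta_0)^2$. So its Chern forms differ from those of $\bigoplus E^a$ by forms $d\eta$ with $\eta$ and $d\eta$ Poincaré bounded. The same is then true for products of Chern forms. ∎

## 5. Opposite filtrations exist locally on $Y$

In §§5–6 we fix a model $f:X\to Y$ satisfying (b).

**Lemma 5.1.** *In a chart, $\dim(F^p(s)\cap W_l^I)$ is constant on the closed stratum $D_I$. Consequently $F^p\cap W_l^I$ and $\Phi_p(W^I,F)$ are holomorphic subbundles on $D_I$.*

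*Proof.* Let $s\in D_J^\circ$ with $J\supset I$. Since $N_I$ is a morphism of type $(-1,-1)$, the space $W_l^I$ is a mixed Hodge substructure of $(W^J,\widehat F_J(s))$. By (H2), the sum of its weights is $\sum_{k\le l}k\dim\mathrm{Gr}_k^{W^I}$, which is independent of $s$.

For any real mixed Hodge structure, the sum of the weights equals $2\sum_pp\dim\mathrm{Gr}_F^p$. Moreover $\widehat F_J(s)$ and $F(s)$ differ by an automorphism preserving $W^I$. So $\sum_p\dim(F^p(s)\cap W_l^I)$, taken over a fixed large finite range of $p$, is constant. Each term is upper semicontinuous, hence constant. Finally, these dimensions determine $\dim\Phi_p$, because two filtrations can always be split simultaneously. ∎

The bundle $\mathrm{Gr}^{W^I}(\overline V|_{D_I})$ has a logarithmic connection with nilpotent residues. By the lemma, $F$ induces on it a filtration by subbundles. Hence:

> **(5.1)** The bundle $\overline E^p|_{D_I}$ is filtered by subbundles. The graded pieces are the canonical extensions of the $p$-th Hodge bundles of the variations $\mathrm{Gr}_l^{W^I}$ on $D_I^\circ$.

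**Lemma 5.2.** *Along any holomorphic arc in $f^{-1}(y)\cap D_I^\circ$, with parameter $\zeta$, the filtration induced by $\widehat F=\widehat F_I$ on $\mathrm{Gr}^{W^I}$ is constant. Moreover*
$$\tfrac{d}{d\zeta}\big(\widehat F^a\cap W^I_l\big)\subset\widehat F^a\cap W^I_l+\widehat F^{a-1}\cap W^I_{l-1}. \tag{5.2}$$

*Proof* (compare [GGLR]). Let $C$ be an irreducible algebraic curve in $f^{-1}(y)\cap D_I^\circ$. Apply (5.1) and Proposition 4.1 on the normalization of $\overline C$. This gives
$$0=\deg\overline\Lambda|_{\overline C}=\sum_l\int_C\omega_H(\mathrm{Gr}_l^{W^I}).$$
By (2.1), the Higgs fields of the graded variations vanish along $C$. Every tangent direction at a smooth point of the reduced variety $f^{-1}(y)\cap D_I^\circ$ is tangent to such a curve. So the graded period maps are locally constant on the smooth locus, and hence on the whole variety.

Let $v$ be a holomorphic section of $\widehat F^a\cap W_l^I$ along the arc. By constancy, $v'=v_1+v_2$ with $v_1\in\widehat F^a\cap W^I_l$ and $v_2\in W^I_{l-1}$. By transversality, $v_2\in\widehat F^{a-1}$. ∎

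Let $R$ be a resolution of the closure of $U\times_MU$ in $X\times X$, chosen to be a model of $Y$. The projections $p_1,p_2:R\to X$ are morphisms of log pairs, and $fp_1=fp_2$.

**Proposition 5.3.** *Every $y\in Y$ has an open neighbourhood $B$ and a filtration of $V_{\mathbb C}|_{B\cap M}$ by local subsystems whose pullback is opposite on $f^{-1}(B)$.*

*Proof.* **Step 1: discs in the fibre.** Take a chart at $x\in f^{-1}(y)$ and a holomorphic disc $\gamma$ in $f^{-1}(y)$ with $\gamma(0)=x$. We claim that, for small $\zeta$, the germ of $\Psi^x$ at $\gamma(\zeta)$ is $\Psi^{\gamma(\zeta)}$.

After shrinking, the punctured disc maps into one stratum $D_I^\circ$. Let $J=\{1,\dots,r\}$. For $j\in J\setminus I$, write $s_j(\gamma(\zeta))=\zeta^{m_j}e^{2\pi ic_j(\zeta)}$ with $m_j>0$. Put
$$N'=\sum_{j\in J\setminus I}m_jN_j,\qquad F'(\zeta)=\exp\Big(\sum_{j\in J\setminus I}c_j(\zeta)N_j\Big)F(\gamma(\zeta)).$$
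Then $\widehat F_I=e^{zN'}F'(\zeta)$, where $z=(2\pi i)^{-1}\log\zeta$.

The graded variations have constant period maps along the punctured disc, so their monodromy $e^{N'}$ is unitary. It is also unipotent, hence trivial. By (H2), $W^J=W^I$.

By (5.2), the filtration $\Phi(W^I,\widehat F_I)$ is stable under differentiation. So it is a constant filtration $\Phi'$ on the universal cover of the punctured disc. Replacing $z$ by $z+1$ shows that $e^{N'}$ preserves $\Phi'$, and hence so does $N'$. Thus
$$\Phi(W^I,F'(\zeta))=e^{-zN'}\Phi'=\Phi'.$$
Let $\zeta\to0$ and use Lemma 5.1. We obtain
$$\Phi'=\Phi(W^J,F'(0))=\exp\Big(\sum c_j(0)N_j\Big)\Phi^x=\Phi^x.$$
By definition $\Phi'=\Phi^{\gamma(\zeta)}$ for $\zeta\ne0$. Complex conjugation proves the claim.

**Step 2: a neighbourhood of the fibre.** Let $\mathcal S$ be the sheaf on $X$ whose sections over $O$ are the filtrations of $V_{\mathbb C}|_{O\setminus D}$ by local subsystems. Over a connected open set, two sections with one common germ are equal.

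Let $O$ be a chart at $x$, and let $\gamma:T\to O\cap f^{-1}(y)$ be a holomorphic map from a disc. Consider the set of $\zeta\in T$ for which $\Psi^{\gamma(\zeta)}$ is the germ of $\Psi^x$. By Step 1, applied at every point of $T$, this set is open and closed. Using chains of discs, it is empty or all of $T$ for any connected complex manifold $T$.

Now take a resolution of the reduced fibre $f^{-1}(y)$. Apply the last statement to the components of the preimage of $O$ that meet the preimage of $x$. By properness, their images cover a neighbourhood of $x$ in the fibre. Therefore $x\mapsto\Psi^x$ is a section of $\mathcal S|_{f^{-1}(y)}$.

The fibre is compact, so this section extends to a neighbourhood of it. Since $f$ is proper, we obtain an opposite filtration $\Psi$ on some $f^{-1}(B)$.

**Step 3: descent to $M$.** By Lemma 3.1, $p_1^*\Psi$ and $p_2^*\Psi$ have the same germ at every point of $R$ over $y$. After shrinking $B$, they agree over $B$. So for $m\in B\cap M$, all points of $f^{-1}(m)$ define the same filtration of $V_{m,\mathbb C}$. This filtration is locally constant in $m$, because $f$ is a closed surjection. ∎

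## 6. Descent of forms

From now on $Y$ is normal at infinity. Let $B\subset Y$ be open. Call a smooth form $\alpha$ on $f^{-1}(B)$ *basic* if $a^*\alpha=b^*\alpha$ over $B$ whenever $a,b:Z\to X$ are morphisms from a smooth variety with $fa=fb$.

This condition is local on $Y$. Basic forms are closed under sums, products and $d$. Smooth functions constant on the fibres of $f$ are basic.

**Lemma 6.1.** *Let $\mathrm{Spec}\,K\to Y$ be a geometric point, with fibres $X_K$ and $R_K$. Any two points of $X_K(K)$ are joined by a finite chain in which consecutive points either lie on a common irreducible component of $X_K$, or are the two images of a point of $R_K(K)$.*

*Proof.* An equivalence class for the relation generated by these steps is the set of $K$-points of an open and closed subset $A\subset X_K$ with $p_1^{-1}A=p_2^{-1}A$.

Let $S$ be the spectrum of the strict henselization of $Y$ at the given point. For a proper $S$-scheme, open and closed subsets correspond bijectively to those of the geometric closed fibre. So $A$ extends to $A_S\subset X_S$ with $p_1^{-1}A_S=p_2^{-1}A_S$.

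Over $M$, the map $R\to X\times_YX$ is surjective. Hence $A_S\cap U_S$ is the preimage of a subset of $M_S$. That subset is open and closed, since $f$ is proper and surjective. Its characteristic function is an idempotent, so it is integral over $\mathcal O(S)$.

Integral closure commutes with étale base change. So this idempotent lies in the local ring $\mathcal O(S)$, and it is $0$ or $1$. Since $U_S$ is dense in $X_S$, the nonempty set $A$ is all of $X_K$. ∎

**Lemma 6.2.** *A holomorphic $q$-form $\alpha$ on $f^{-1}(B)$ is basic if it satisfies the following conditions.*

* **(B1)** $p_1^*\alpha=p_2^*\alpha$.
* **(B2)** *$\alpha(v_1,\dots,v_q)=0$ whenever all $v_i$ are tangent to a stratum $D_I^\circ$ and $v_1$ is the derivative of a holomorphic arc in some $f^{-1}(y)\cap D_I^\circ$.*

*Proof.* Let $a,b:Z\to X$ satisfy $fa=fb$, with $Z$ smooth and irreducible. Apply Lemma 6.1 with $K=\overline{\mathbb C(Z)}$ to the points $a$ and $b$. Resolve the irreducible components that occur in the chain, and lift the points to these resolutions.

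All these data are defined over a finite extension of $\mathbb C(Z)$. They therefore spread out over a smooth irreducible $Z'$ with a dominant étale map to $Z$. By continuity, it suffices to prove $a^*\alpha=b^*\alpha$ on $Z'$. We obtain $Y$-morphisms $a=a_0,\dots,a_m=b$ from $Z'$ to $X$, and each consecutive pair is of one of two kinds.

For the first kind, the pair is obtained from a map $Z'\to R$ by composing with $p_1$ and $p_2$. The two pullbacks of $\alpha$ agree by (B1).

For the second kind, there are a smooth projective morphism $\pi:T\to Z'$ with connected fibres, a $Y$-morphism $g:T\to X$, and two sections of $\pi$ whose composites with $g$ give the pair. A dense open subset of $T$ maps into a single stratum. By (B2), vertical vectors annihilate $g^*\alpha$ there, and hence everywhere. So $g^*\alpha$ is a holomorphic section of $\pi^*\Omega^q_{Z'}$. The fibres of $\pi$ are compact and connected, so this section is pulled back from $Z'$. Its pullbacks by the two sections therefore agree. ∎

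**Proposition 6.3.** *Let $\Psi^0,\dots,\Psi^m$ be filtrations of $V_{\mathbb C}|_{B\cap M}$ by local subsystems whose pullbacks are opposite on $f^{-1}(B)$. Put $\beta_i=\nabla^{\Psi^i}-\nabla^{\Psi^0}$. For every representation $\tau$ of $L$, the holomorphic forms*
$$\alpha=\operatorname{tr}\big(\tau(\beta_{i_1})\wedge\dots\wedge\tau(\beta_{i_q})\big)$$
*are basic. If $q\ge1$ and $\tau$ extends to $G$, they vanish.*

*Proof.* Over $M$, the variation and the filtrations are pulled back from $M$. So $p_1^*\alpha=p_2^*\alpha$ on a dense open set, which gives (B1).

For (B2), take a chart at $x\in D_I^\circ$, so that $I=\{1,\dots,r\}$ and $\widehat F_I=F$. Write $W=W^I\overline E_x$. Extend $v\in T_xD_I$ to a constant vector field. Then $\nabla_v$ is ordinary differentiation of $H$-valued functions.

By Lemma 5.1, $\theta(v)$ preserves $W$. For a vector $v_1$ as in (B2), (5.2) shows that $\theta(v_1)W_l\subset W_{l-1}$. By Lemma 3.2, $\beta_i(v)$ is the commutator of $\theta(v)$ with an operator preserving $W$. Hence
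$$\beta_i(v)W_l\subset W_l,\qquad \beta_i(v_1)W_l\subset W_{l-1}.$$

Choose an $L$-frame at $x$. Let $Q\subset L$ be the stabilizer of $W$, and let $Q_1\subset Q$ be the kernel of the action on $\mathrm{Gr}^W$. Then $\beta_i(v)\in\mathrm{Lie}\,Q$ and $\beta_i(v_1)\in\mathrm{Lie}\,Q_1$. The subgroup $Q_1$ is normal and unipotent, so it acts trivially on the composition factors of $\tau|_Q$. Each term of $\alpha(v_1,\dots,v_q)$ is the trace of a product of operators from $\tau(\mathrm{Lie}\,Q)$, one of which is in $\tau(\mathrm{Lie}\,Q_1)$. So each term vanishes, and Lemma 6.2 applies.

Now suppose that $\tau$ extends to $G$, and work off $D$. Let $\delta$ be the graded commutator with $\tau(\theta)$. It is a derivation, $\operatorname{tr}\circ\,\delta=0$, and $\delta^2=0$ because $\theta\wedge\theta=0$. By (3.2), each $\tau(\beta_i)$ lies in the image of $\delta$. So does every nonempty product of them, and its trace is zero. ∎

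**Lemma 6.4.** *A closed basic $m$-form $\alpha$ on $X$ defines a class $[\alpha]_Y\in H^m(Y,\mathbb C)$ with $f^*[\alpha]_Y=[\alpha]$. This assignment is linear, multiplicative and compatible with pullback, and it kills differentials of basic forms. If all components of $\alpha$ have holomorphic degree at least $k$, then $[\alpha]_Y\in F^k$.*

*Proof.* Choose a proper hypercovering $X_\bullet\to Y$ with smooth projective terms, together with a $Y$-morphism $g:X_0\to X$. By [D1, §§5.3, 6.2, 8.1–8.2], the total complex of the smooth de Rham complexes of the $X_p$ computes $H^*(Y,\mathbb C)$. The filtration by holomorphic degree induces the Hodge filtration.

Since $\alpha$ is basic, $g^*\alpha$ does not depend on $g$, and its two pullbacks to $X_1$ agree. So $\alpha\mapsto(g^*\alpha,0,0,\dots)$ is a filtered map of differential graded algebras from the basic forms to the total complex.

Any two such hypercoverings are dominated by a third. Hypercoverings can also be chosen compatibly with a morphism $Y'\to Y$ [D1, 6.2.8]. This gives independence of choices and compatibility with pullback. ∎

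## 7. Proof of Theorem A

Any two models are dominated by a third, and $\overline\Lambda$ commutes with pullback. So (b) does not depend on the model.

**(c) implies (a).** Take $P=c_1(\Lambda)$.

**(a) implies (b).** Let $C\subset X$ be an irreducible curve not contained in $D$. Proposition 4.1 and (a) give
$$\deg\overline\Lambda|_C=\int_{C\setminus D}f^*\omega_H=\langle c,f_*[C]\rangle.$$
By Chow's moving lemma, such curves generate all 1-cycles on $X$ modulo rational equivalence. So $\deg\overline\Lambda|_C=\langle c,f_*[C]\rangle$ for every curve $C$. This is zero when $C$ is contracted.

**Construction of $\chi_Y$, assuming (b).** By Proposition 5.3, we can cover $Y$ by finitely many open sets $B_i$, with filtrations $\Psi^i$ on $B_i\cap M$ whose pullbacks are opposite. Choose a subordinate partition of unity $\rho_i$ whose pullback to $X$ is smooth, for example by restriction from a projective space containing $Y$. Form the connection $\nabla^\rho$.

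By (3.3), the form $\operatorname{tr}\tau(\Theta^\rho)^k$ is, locally on $Y$, a polynomial in the $\rho_i$, the $d\rho_i$ and the forms of Proposition 6.3. Hence $P(\nabla^\rho)$ is basic, and we define
$$\chi_Y(P)=[P(\nabla^\rho)]_Y .$$
This is a ring homomorphism, and $f^*\chi_Y(P)=P(\overline E)$.

Consider a second choice of cover, filtrations and partition of unity. Every convex combination of the two connections is of the same type, for the union of the covers. Their difference is locally a combination of forms $\beta_i$ with basic functions as coefficients. So the transgression form (4.1) is basic, by Proposition 6.3. Hence $\chi_Y$ is independent of these choices.

**Property 3.** Choose a model $X'\to Y'$ with a morphism $X'\to X$ over $\varphi$, by resolving the closure of $M'\times_MU$ in $Y'\times X$. A curve contracted in $Y'$ maps into a fibre of $f$, so (b) holds for $Y'$. Pull back the cover, the filtrations and the partition of unity. The resulting connection is the pullback of $\nabla^\rho$, so Lemma 6.4 gives $\chi_{Y'}=\varphi^*\chi_Y$. The same argument for $\varphi=\mathrm{id}$, and any model dominating $X$, shows that $\chi_Y$ is independent of the model.

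**Property 1 and (c).** Property 3, applied to $g$, gives $g^*\chi_Y(P)=P(\overline E)$. Proposition 4.1 identifies this class with that of the Chern–Weil current. Applying this to a log resolution of $\overline Z$ proves (c) and the rationality of the integral.

Over $M$, the two pullbacks of the connection $\nabla^\rho$ to $X_1$ agree. So $\nabla^\rho$ is a connection on the simplicial $L$-bundle obtained from $E$. Chern–Weil theory for simplicial manifolds [Du] gives $\chi_Y(P)|_M=P(E)$.

**Property 2.** By (3.3), $\Theta^\rho$ has components of types $(2,0)$ and $(1,1)$ only. So $\chi_Y(P)\in F^k$ by Lemma 6.4. The kernel of $f^*$ on $H^{2k}(Y)$ is $W_{2k-1}$ [D1, 8.2.5], and $f^*\chi_Y(P)$ is rational. This gives the second assertion.

**Property 4.** Let $\tau$ be a representation of $G$ and let $k>0$. Every term of (3.3) contains some $\beta_i$. So $\operatorname{tr}\tau(\Theta^\rho)^k=0$ by Proposition 6.3, and Borel's theorem applies.

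**The Chow classes.** Suppose that $V$ is integral. For $x\in X$, let $\mathcal H_x$ be the weight-graded of the limit at $x$. It is a direct sum of pure rational Hodge structures.

The proof of Lemma 3.1 shows that $\mathcal H_x\cong\mathcal H_{x'}$ when $x,x'$ are the two images of a point of $R$. Along a disc in a fibre of $f$ we have $W^I=W^J$, by Step 1 of Proposition 5.3. By Lemmas 5.1 and 5.2, $\mathcal H_x$ is therefore constant along the disc, including its centre. So its isomorphism class is constant on each irreducible component of a fibre. By Lemma 6.1 with $K=\mathbb C$, it is constant on the whole fibre.

For a proper surjective morphism, pullback on rational operational Chow groups is injective, and the sequence
$$0\to A^k(Y)_{\mathbb Q}\to A^k(X)_{\mathbb Q}\to A^k(X\times_YX)_{\mathbb Q}$$
is exact, the last map being the difference of the two pullbacks [Ki, Theorem 2.3]. So it suffices to prove $a^*c_k(\overline E^p)=b^*c_k(\overline E^p)$ for $a,b:Z\to X$ with $fa=fb$ and $Z$ smooth, projective and irreducible. We may replace $Z$ by a generically finite cover.

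On a dense open subset of $Z$, each of $a$ and $b$ maps into a single stratum. Let $V_a$ and $V_b$ be the pullbacks of the corresponding graded variations. Their fibres are isomorphic at every point. By Baire's theorem, one flat rational graded isomorphism $V_a\to V_b$ respects the Hodge structures on a whole ball, and hence on the universal cover.

The monodromy orbit of this isomorphism consists of Hodge classes of a fixed norm in a lattice, so the orbit is finite. After passing to a cover, we may therefore assume that $V_a\cong V_b$ on the complement of a simple normal crossing divisor. By (5.1), $a^*\overline E^p$ and $b^*\overline E^p$ then have filtrations with isomorphic graded bundles. The Whitney formula finishes the proof. ∎

## 8. Proof of Theorem B

We use the following facts from [BFMT, Theorems 1.1 and 1.2].

* A power of $\Lambda$ descends to $M$. The ring of sections of its powers that have moderate growth is finitely generated, and $M^{BB}$ is its $\mathrm{Proj}$. A section has moderate growth if its pullback extends to the canonical extension on a dominating log pair.
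* The period map of any variation on a log pair that factors through $M$ extends to a morphism to $M^{BB}$. For sufficiently divisible $n$, the ample bundle $\mathcal O(n)$ pulls back to the canonical extension of $\Lambda^n$.

We first show that $M^{BB}$ is normal at infinity. Let $\nu:Y^+\to M^{BB}$ be the normalization of $M^{BB}$ in $M$. It is finite, and an isomorphism over $M$. The morphism from a dominating log pair factors through $Y^+$. Hence every section of $\nu^*\mathcal O(n)$ has moderate growth, and so comes from $M^{BB}$. For large $n$ these sections generate $\nu_*\mathcal O_{Y^+}\otimes\mathcal O(n)$. Thus $\nu$ is an isomorphism.

**(i)** If $\Gamma$ is neat, then $M$ carries a variation. Its local monodromies are unipotent by Borel's monodromy theorem. Condition (b) holds because a power of $\overline\Lambda$ is pulled back from $M^{BB}$. So Theorem A applies.

**(ii)** Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, and put $\Pi=\Gamma/\Gamma'$. Let $M'\subset\Gamma'\backslash\mathbb D$ be the reduced preimage of $M$. By [BBT], it is a quasi-projective variety, finite over $M$, with $M'/\Pi=M$.

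Let $Y'$ be the normalization of $M^{BB}$ in $M'$. It is normal at infinity, and it satisfies (b) as in (i). The group $\Pi$ acts on it. Since $M^{BB}$ is normal at infinity, $Y'/\Pi=M^{BB}$.

Apply Theorem A, with $\mathbf t=\emptyset$, to each connected component of $Y'$. Every element of $\Pi$ pulls the variation back to an isomorphic one. By functoriality, the classes $\chi_{Y'}(c_k(E^p))$ are $\Pi$-invariant. There is an isomorphism of rings and of mixed Hodge structures
$$H^*(M^{BB},\mathbb Q)\cong H^*(Y',\mathbb Q)^\Pi .$$
So these classes define classes $c_k^{BB}(E^p)\in F^kH^{2k}(M^{BB},\mathbb C)$. By functoriality again, they do not depend on $\Gamma'$. Property 4, applied to the standard representation, gives $\prod_pc^{BB}(E^p)=1$.

Finally, let $\phi:S\to M$ be given. We may shrink $S$ so that it is smooth and quasi-projective. Choose a connected finite étale cover $S'\to S$, of degree $d$, whose period map lifts to $M'$. Choose a smooth projective compactification $X'$ of $S'$ with normal crossing boundary, such that the lift extends to $g:X'\to Y'$. By property 1,
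$$d\int_SP(\nabla^h)=\langle P(\overline E),[X']\rangle=\langle g^*\chi_{Y'}(P),[X']\rangle=d\,\big\langle P(c^{BB}),\phi_*[S]\big\rangle .$$
The second expression is rational. ∎
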